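# Kazhdan–Lusztig theory for symplectic resolutions via characteristic $p$ and monopoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any conical symplectic resolution with a Hamiltonian $\mathbb G_m$-action having finitely many fixed points. We compute the characters of all simple modules in category $\mathcal O$ of its quantizations at sufficiently dominant rational parameters. The multiplicities are given by the Kazhdan–Lusztig polynomials attached to the wall-crossing matrix of $K$-theoretic stable envelopes. We also prove the analogue of Jantzen's conjecture. The proof combines tilting bundles coming from Azumaya algebras in characteristic $p$ with a positivity theorem coming from hyperkähler geometry.

**Table of Contents**

1. Introduction
2. The hyperkähler structure
3. Positivity of the semiregular bimodule
4. Limit Hodge structures
5. Tilting bundles from characteristic $p$
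6. The algebra of a wall
7. Proof of the main theorem

## 1. Introduction

**1.1.** Let $X\to Y$ be a conical symplectic resolution of dimension $2n$ over $\mathbb C$. Let $\mathsf T=\mathbb G_m$ act on $X$, preserving the symplectic form $\omega$ and commuting with the contracting action. Assume that $X^{\mathsf T}$ is finite. We replace the contracting action by the canonical one of §2, for which $\omega$ has degree $2$.

Fix an equivariant ample line bundle $\mathcal L$. For a fixed point $F$, write $\theta_F$ for the $\mathsf T$-weight of $\mathcal L|_F$ and $C_F$ for the attracting cell. Let $a_1,\dots,a_n$ be the positive weights of $T_FX$, and $n_F$ their sum.

For $\ell\in\mathbb Q$, let $\mathcal A_\ell$ be the algebra of global sections of the quantization with period $\ell c_1(\mathcal L)$, and let $\mathcal O_\ell$ be its category $\mathcal O$, see [BPW], [BLPW]. We take $\ell$ sufficiently large in its class modulo $\mathbb Z$. Then $\mathcal O_\ell$ is the geometric category $\mathcal O$, which depends only on the period modulo $\operatorname{Pic}X$. Every rational period is congruent to one of this form. Put
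$$c_F=\ell\theta_F-n_F/2,\qquad \chi_F=t^{c_F}\prod\nolimits_i(1-t^{-a_i})^{-1}.$$

**1.2.** For generic $\gamma\in\mathbb R$, the *stable envelope* $\mathrm{St}^\gamma_F\in K_{\mathsf T\times\mathbb G_m}(X)$ is determined by three conditions, cf. [Ok]:

- it is supported on $C_F$ and the cells $C_E$ with $\theta_E<\theta_F$;
- it equals $\mathcal O_{C_F}$ away from the latter cells;
- its $\mathsf T$-weights at such $E$ lie in the interval of length $n_E$ centered at $n_F/2+\gamma(\theta_E-\theta_F)$.

Let $v$ be the shift raising conical degrees by one, and put $\bar v=v^{-1}$. The envelopes on the two sides of $\ell$ are related by a unitriangular matrix:
$$\mathrm{St}^{\ell+}_F=\sum\nolimits_E\mathsf R_{EF}(v)\,t^{c_E-c_F}\,\mathrm{St}^{\ell-}_E .$$

**Theorem 1.2.1.** (i) *One can multiply each pair $\mathrm{St}^{\ell\pm}_F$ by a power of $v$ so that $\mathsf R\bar{\mathsf R}=1$, and the resulting matrix $\mathsf R$ is unique. There is a unique unitriangular matrix $G$, with off-diagonal entries in $v\mathbb Z[v]$, such that $\bar G=G\mathsf R$.*

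(ii) *The simple objects of $\mathcal O_\ell$ are the heads $L_F$ of highest weight modules $\Delta_F$ with characters $\chi_F$, and $[\Delta_F:L_E]=G_{EF}(1)$. Thus*
$$\operatorname{ch}L_F=\sum\nolimits_E(G^{-1})_{EF}(1)\,\chi_E .$$

(iii) *The Jantzen filtration of $\Delta_F$, obtained by varying $\ell$, has semisimple layers. The multiplicity of $L_E$ in the $j$-th layer is the coefficient of $v^j$ in $G_{EF}$.*

**1.3.** For the cotangent bundle of a flag variety, statements (ii) and (iii) correspond to the conjectures of Kazhdan–Lusztig [KL] and Jantzen, proved in [BB1], [BrK], [BB2].

For the Hilbert scheme of the plane, $\mathcal A_\ell$ is the spherical Cherednik algebra studied in [BFG]. Its multiplicities are known through $q$-Schur algebras [Ro]. The comparison with stable envelopes is the subject of the Gorsky–Neguț conjecture, see [GN], [KS]. For Higgs and Coulomb branches see [We].

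These computations of multiplicities rest on a model of the category by constructible sheaves or Lie theory. Theorem 1.2.1 requires no such model. The expectation that equivariant $K$-theory governs the representations of every symplectic resolution is due to Bezrukavnikov and Okounkov, see [Ok] and Hikita's formulation [Hi].

**1.4.** The proof has two ingredients. The first is the method of [BFG], [BK3], [Ka]: Hamiltonian reduction in characteristic $p$ gives Azumaya algebras, and splitting them gives tilting bundles. From these we extract a graded quasi-hereditary algebra with a duality, whose bar involution is $\mathsf R$. This step is close to [Lo2].

The second ingredient replaces the decomposition theorem. We prove a positivity theorem for local cohomology along the attracting set, an analogue of the semiregular bimodule [Ar]. It is in the spirit of the Schmid–Vilonen conjecture [SV]. At $\hbar=0$ it follows from $L^2$ Hodge theory, and a maximum principle for monopoles extends it to all $\hbar$. The final induction borrows from [EW] the idea of factoring the Lefschetz operator.

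**Remark 1.4.1.** We obtain positivity of the grading on each subquotient of the tilting algebra attached to a wall. We do not prove positivity for the whole algebra, which would be the general Lusztig conjecture in characteristic $p$.

## 2. The hyperkähler structure

**2.1. The twistor family.** We may assume $X\ne Y$. Let $\zeta:\mathcal X\to\mathbb A^1$ be the twistor deformation of $(X,\mathcal L)$, with affinization $\mathcal Y$. Its fibers over $\zeta\ne0$ are affine. The torsor of $\mathcal L$ is symplectic, and $\zeta$ is the moment map of its structure group $S=\mathbb G_m$ [Ka, §2.1].

The flop $\mathcal X'=\operatorname{Proj}\bigoplus_{k\ge0}\Gamma(\mathcal L^{-k})$ is the twistor deformation of a symplectic resolution $X'$ [Na2]. Both families coincide with $\mathcal Y$ over $\mathcal U=\mathcal Y\smallsetminus Y^{\rm sing}$. The complement of $\mathcal U$ in $\mathcal Y$ has codimension at least $3$.

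Put $\widetilde Y=\operatorname{Spec}\bigoplus_{k\in\mathbb Z}\Gamma(\mathcal X,\mathcal L^k)$. This is a torus quotient of the spectrum of the relative Cox ring of a crepant resolution. Hence it is of finite type and has rational singularities [BCHM], [BM]. It contains the union $Z$ of the torsors over $\mathcal X$ and $\mathcal X'$, with complement of codimension at least $2$. So it is a symplectic variety [Na1]. The contracting action has a contracting lift to $\widetilde Y$, because a product of sections of nontrivial powers of $\mathcal L$ is never a unit.

We apply the following result to $\widetilde Y$.

**Theorem 2.1.1** ([XZ, §6], [Od, Theorems 1.1, 1.2, Corollary 1.3, Lemma 2.1]). *Let a torus act on a conical symplectic variety, rescaling its form and containing a contracting subgroup. After enlarging the torus, the regular locus has a hyperkähler cone metric, invariant under the compact torus, whose Euler field comes from the torus. The radius $r$ is bounded above and below by constant multiples of a continuous, proper, homogeneous function $r_0$.*

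The given form is parallel. After modifying the metric by a parallel endomorphism, it is the holomorphic form of the hyperkähler structure.

**2.2. Quotients and rotations.** Let $\vec\zeta$ be the hyperkähler moment map of the circle in $S$. Let $\mathcal N$ be the set of regular points where $\vec\zeta\ne0$. Write $\mu_I$ for the real moment map of $\mathsf T$, increasing along $|t|\to\infty$. Let $f=(f_1,\dots,f_N)$ be homogeneous functions of positive $\mathsf T$-weight which cut out the attracting set $\mathcal Y_+$.

**Proposition 2.2.1.** (i) *The quotients $M_{\vec\zeta}$, $\vec\zeta\ne0$, are complete hyperkähler manifolds. In the original complex structure, $M_{\vec\zeta}$ is $\mathcal X_\zeta$ if $\zeta\ne0$, and is $X$ or $X'$ otherwise.*

(ii) *The group $SU(2)$ acts on $\mathcal N$, rotating the complex structures. The Euler grading of $\mathbb C[\widetilde Y]$ is integral. The element $j\in SU(2)$ induces a graded antilinear Poisson automorphism $\rho$, with $\rho^2=(-1)^{\deg}$, which reverses the weights of $S$ and $\mathsf T$.*

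(iii) *On $\{|f|\le1,\ |\vec\zeta|\le1\}$ one has $\mu_I\ge cr^2-C$ with $c>0$.*

*Proof.* The function $r^2$ is convex along real one-parameter subgroups of the torus, and its slopes are the real moment maps.

We claim that $\mathcal N\subset Z$ and that $(r,\vec\zeta):\mathcal N\to\mathbb R_{\ge0}\times(\mathbb R^3\smallsetminus0)$ is proper. Let $z_i\to z\in\widetilde Y$, with $\vec\zeta(z_i)$ tending to a nonzero limit. If $z\notin Z$, then $\zeta(z)=0$ and the $S$-orbit of $z$ is a point. On the other hand, $r^2$ grows along the $S$-orbit of $z_i$, in one direction, with slope bounded away from zero. This contradicts the continuity of $r_0$, and the claim follows.

The Kempf–Ness argument now identifies the quotients. They are complete because $r$ is proper and $|dr|\le1$.

The three rotational Killing fields preserve $r$ and $|\vec\zeta|$. Hence they are complete on $\mathcal N$ and integrate to $SU(2)$. A holomorphic function $g$ of degree $d$ restricts on each orbit to a holomorphic section of $\mathcal O_{\mathbb P^1}(d)$, so $d$ is an integer. The function $\rho(g)=\overline{g\circ j}$ is holomorphic off $\{\zeta=0\}$, locally bounded and homogeneous. It is therefore regular. This proves (ii).

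For (iii), suppose that $r(z_i)\to\infty$ in the given set. A rescaled limit point lies over $Y_+$. So it can be moved arbitrarily close to the vertex by some $(t,s)\in\mathsf T\times S$ with $|t|\le1$. Thus $r((t,s)z_i)\le r(z_i)/2$ for large $i$. Convexity and the bound on $\vec\zeta$ give $\mu_I(z_i)\ge c\,r(z_i)^2$. ∎

The automorphism $\rho$ exchanges $\mathcal X$ and $\mathcal X'$. It preserves each component of the $\mathsf T$-fixed locus, since $SU(2)$ is connected.

**2.3. Quantization.** Put $\mathcal B=\mathbb C[\hbar,\zeta]$, with both variables of degree $2$, and $\mathfrak m=(\hbar,\zeta)$. Let $\mathcal O_\hbar$ be the canonical quantization of $\mathcal X$, see [BK1], [Lo1], and let $\mathcal A$ be its algebra of global sections. Quantized objects are always graded, and are obtained as graded limits of their reductions modulo powers of $\mathfrak m$.

The canonical quantization is even. It agrees over $\mathcal U$ with that of $\mathcal X'$, since $H^1(\mathcal U,\mathcal O)=0$. So $\rho$ lifts to an antilinear anti-automorphism $*$, with
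$$a^{**}=(-1)^{\deg a}a,\qquad \hbar^*=-\hbar,\qquad\zeta^*=-\zeta .$$
A *Hermitian form* on a graded module is a $\mathcal B$-valued form of degree zero, linear in the second variable, such that
$$\langle u,au'\rangle=\langle a^*u,u'\rangle,\qquad \langle u,u'\rangle^*=(-1)^{\deg u}\langle u',u\rangle .$$

Let $\hat\mu$ be the quantum moment map of $\mathsf T$. Near $F$ the quantization is a formal Weyl algebra. We normalize $\zeta$ and $\hat\mu$ so that the highest weight at $F$ is $\theta_F\zeta-n_F\hbar/2$. Then $\hat\mu^*=-\hat\mu$. On $\mathsf T$-equivariant modules, $\mu=\hbar\cdot\mathrm{weight}-\hat\mu$ is a central operator.

## 3. Positivity of the semiregular bimodule

**3.1. The bimodule.** Let $X_\pm$ be the attracting and repelling sets, and put
$$\mathbb T=H^n_{X_+}(X,\mathcal O_\hbar).$$
The cells $C_F$ filter local cohomology along $X_+$. This shows that the other cohomology groups vanish and that each $\mathsf T$-weight space of $\mathbb T$ is a finite free $\mathcal B$-module. The bimodule $\mathbb T$ can be computed on $Y$, so $*$ carries it to local cohomology along $X_-$.

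The graded dual of $H^{2n}_{X_+\cap X_-}(\mathcal O_\hbar)$ is free of rank one over $\mathcal A$, as it is so modulo $\mathfrak m$. Choose a homogeneous generator. The cup product and $*$ then give a form on $\mathbb T$ which is invariant for the left action of $\mathcal A$. It is perfect, because the two cell filtrations are dual by Serre duality.

Shift the grading by $n$. A scalar multiple of the form is Hermitian modulo $\hbar$. Averaging it with its adjoint, we obtain a perfect Hermitian form.

**3.2. Twistor bundles.** Let $\rho$ act antilinearly on $\mathbb C[u_1,u_2]$ by $u_1\mapsto u_2\mapsto-u_1$. The quadratic forms $q$ with $\rho q=-q$ constitute a copy of $\mathbb R^3$. A *line* is a pair $(\vec\hbar,\vec\zeta)$ of such forms.

Fix a weight space $H$ of $\mathbb T$ and a line. Substitution makes $H$ a vector bundle on $\mathbb P^1$. We reglue it over $u_1u_2\ne0$ by $\exp(\pm z\mu/u_1u_2)$, where $z>0$ and the sign is fixed in §3.3. This is the twist by Hitchin's line bundle [Hit], and it is covariant under $SU(2)$. Rescaling the line is equivalent to rescaling $z$, so we take $z=1$ unless stated otherwise.

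The form pairs antipodal fibers and induces a Hermitian form on global sections. Call the line *positive* if the bundle is trivial and this form is positive definite. This is an open condition. On a positive line every fiber inherits a *Hodge norm* from the space of sections.

**Theorem 3.2.1.** *For one choice of the overall sign of the form, all lines are positive, for all weight spaces.*

The proof occupies §§3.3–3.5. We use two standard facts.

(a) Fix $\vec\hbar$ and a point of $\mathbb P^1$. Over an open set of $\vec\zeta$ consisting of positive lines, the Ward correspondence gives a unitary solution of the Bogomolny equation [Hit]. Hence $\log\|s\|$ is subharmonic in $\vec\zeta$ for any holomorphic section $s$ of $H$.

(b) Suppose that the Hodge norms of a basis of $H$ stay uniformly bounded on a convergent sequence of positive lines. Then the limit line is positive. Indeed, self-duality bounds the orthonormal frames of global sections, and Montel's theorem gives an orthonormal frame in the limit.

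**3.3. The classical case.**

**Lemma 3.3.1.** *On the lines $(0,\vec\zeta)$ with $\vec\zeta\ne0$ the bundle is trivial. The values of the Hermitian form on the sections through a fixed element of $H$ are uniformly bounded for $0<|\vec\zeta|\le1$.*

*Proof.* Let $V$ be the Killing field of $\mathsf T$ on $M=M_{\vec\zeta}$. The form $dV^\flat$ has type $(1,1)$ for every complex structure, and a suitable multiple defines a hyperholomorphic line bundle. For each complex structure $I$ this bundle is holomorphically trivial, with metric $e^{-\mu_I}$ after rescaling $\mu_I$. Its transition function on the twistor space is $\exp(\pm\mu/u_1u_2)$. This fixes the sign in §3.2.

Write $T^*_{\mathbb C}M=E\otimes\mathbb C^2$, so that $\Lambda^{0,n}_I=\Lambda^nE\otimes\mathcal O(n)|_I$. By the Kähler identities for hyperholomorphic bundles [Ve], the Dolbeault Laplacian does not depend on $I$. Let $\mathscr H$ be its $L^2$ kernel. Since $M$ is complete, the elements of $\mathscr H$ are $\bar\partial_I$-closed and coclosed for all $I$.

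Represent an element of $H/\hbar H$ by a Čech cocycle for the sets $\{f_i\ne0\}$. Use a partition of unity pulled back by $f$, with bounded derivatives, to convert it into a closed $(0,n)$-form $\alpha$ supported in $\{|f|\le1\}$.

Regular functions grow polynomially in $r$. So do their differentials, by the Cheng–Yau estimate. The volume form is a multiple of $|\omega^n|^2$, so homogeneity on $\mathcal X$ gives $\operatorname{vol}\{r\le R\}=O(R^{4n})$. Proposition 2.2.1(iii) now shows that $\alpha\in L^2(e^{-\mu_I})$. All these bounds are uniform for $0<|\vec\zeta|\le1$. By $SU(2)$-symmetry they hold for every $I$. The same estimates apply to the primitives attached to coboundaries.

Harmonic projection thus maps our bundle to the trivial bundle with fiber $\mathscr H$. The map is holomorphic. Indeed, its matrix coefficients are fiber integrals of products of $\bar\partial$-closed forms on the twistor space.

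The Hermitian pairing is Serre duality, so it is a constant multiple of $\int\bar\alpha_{-I}\wedge\alpha'_I\wedge\omega_I^n$. By completeness this integral is unchanged by harmonic projection. Since the pairing is perfect, the map is injective.

Hence the bundle has no summand of positive degree. Being self-dual, it is trivial. The final assertion follows from the $L^2$ bound. ∎

The same proof applies to a flat space. For $n=1$ the integral above is a constant multiple of the $L^2$ product.

**3.4. Large $\vec\zeta$.**

**Lemma 3.4.1.** *If $\vec\hbar$ stays in a bounded set, all lines with $|\vec\zeta|$ large are positive.*

*Proof.* Consider first $\mathbb C^2$, with weights $\pm a$ and no parameter $\zeta$. Up to twists, the weight spaces are the symmetric powers of $\mathbb C[\hbar,\mu]/(\mu^2-a^2\hbar^2/4)$. The bundle attached to this module is trivial on every line, because $\sinh x/x\ne0$ for real $x$. So the signatures do not depend on $\vec\hbar$. By the remark ending §3.3, the forms are all definite of one sign.

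Taking tensor products, the forms for any flat space are definite, with a sign depending only on $n$. We choose the overall sign to make them positive.

In general, rotate and rescale to the line $(\vec\hbar/z,\,u_1u_2)$, with $z\to\infty$. On each hemisphere use the resolution, $X$ or $X'$, which is $M$ at its pole. Split the cell filtration of $H$ over $\mathcal B$. Along the equator the cells are closed, and $H$ is canonically the sum of their contributions.

The clutching function therefore has the form $g_-g_0g_+$. Here $g_\pm$ are bounded and unitriangular, and $g_0$ is block diagonal and contains the exponential. Absorb the scalar factors $e^{-z\mu_I(F)/2}$ into the two frames. The function $\mu_I$ increases when one passes to a cell in the boundary of a given cell. Hence $g_\pm$ now tend to $1$ exponentially.

Each diagonal block is computed in the formal Weyl algebra at $F$, where we may take $\hat\mu$ quadratic. Give the generators order $1$ and $\hbar$ order $2$. The change of Darboux coordinates along the equator preserves the order filtration, and its leading term is linear. Rescale the generators by $z^{1/2}$. As $z\to\infty$, the clutching function and the pairing converge to those of the flat space $T_FM$ on the line $\vec\hbar$. The limit is positive, so the lemma follows by openness. ∎

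**3.5. Proof of Theorem 3.2.1.** By the two lemmas, the lines $(0,\vec\zeta)$ with $\vec\zeta\ne0$ are positive. By (b), so is $(0,0)$.

Fix $\vec\hbar$, and take a large ball of $\vec\zeta$ on whose boundary all lines $(s\vec\hbar,\vec\zeta)$, $0\le s\le1$, are positive. Consider the set of $s$ for which the whole ball is positive. It is open and contains $0$. For $s$ in this set, (a) and the maximum principle bound the Hodge norms by their boundary values. So the set is closed, by (b), and it contains $1$. ∎

## 4. Limit Hodge structures

**4.1. Polarizations.** Specialize $H$ at $(\hbar,\zeta)=(1,\gamma)$ with $\gamma\in\mathbb Q$. Let $F_p$ be the image of the elements of degree $p$. This filters the even and odd parts separately, and $\mu F_p\subset F_{p+2}$. We always evaluate forms on homogeneous lifts.

Call such a filtered space *polarized* if each $F_p$ is nondegenerate and $\langle u,u\rangle>0$ for nonzero $u\in F_p\cap F_{p-2}^\perp$.

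The eigenvalues of $\mu$ are rational, by the cell filtration. Give the generalized eigenspace $H^h$ the filtration induced on $H^{\ge h}/H^{>h}$. Let $N=\mu-h$, and let $W$ be its monodromy filtration, so that $NW_j\subset W_{j-2}$.

**Proposition 4.1.1.** *After possibly twisting $*$ and the form by $(-1)^{\deg}$, there is a sign $\varsigma$ such that the following holds for all $H,\gamma,h$. The Lefschetz decomposition of $\operatorname{gr}^WH^h$ is strictly compatible with $F$. The primitive part of $\operatorname{gr}^W_j$ is polarized by $\langle u,(\varsigma N)^ju'\rangle$.*

*Proof.* On the line $(u_1u_2,\gamma u_1u_2)$ the bundle is the Rees bundle of $e^{\pm z\mu/2}F$ and its orthogonal filtration. By Theorem 3.2.1 these form a polarized complex variation of Hodge structure on $\operatorname{Re}z>0$. The sign of the polarization in degree $p$ is $(\pm1)^p$.

The semisimple part of $\mu$ moves $F$ holomorphically in $e^{-cz}$, for some $c>0$. The limit is the filtration induced on the subquotients for one of the two orderings of the eigenvalues. Schmid's nilpotent orbit and $SL_2$-orbit theorems [Sch] say that this limit, together with $W$, is a polarized mixed Hodge structure. The other ordering gives the conjugate Hodge filtration. Passing to it changes only the two uniform signs in the statement. ∎

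We make this twist once and for all. In particular, the pairing
$$F_p\operatorname{gr}^W_j\times F_{p+2j}\operatorname{gr}^W_{-j}\to\mathbb C\quad\text{is perfect.}\tag{4.1.2}$$

**4.2. A norm estimate.** Put $\epsilon=\ell\hbar-\zeta$, and work at $\hbar=1$ on a small disc around $\epsilon=0$. Let $V$ be the summand of $H$ belonging to the eigenvalues $h_0+\theta\epsilon$, for a fixed $h_0$. Assume that $\mu$ is semisimple on $V$ for $\epsilon\neq0$. Then each eigenspace at a rational $\epsilon\ne0$ is polarized and has a Hodge norm.

Let $D\subset V$ be the saturated eigenbundle for the largest $\theta$, and $K$ the saturated sum of the other eigenbundles. What follows also holds with the smallest $\theta$.

**Lemma 4.2.1.** *If $s$ is a section of $D$ lying in $K+\epsilon^jV$, then $\|s\|^2=O(|\epsilon|^j)$.*

*Proof.* Fix the point of $\mathbb P^1$ at which $\hbar=1$, and let $\vec\epsilon=(\epsilon,\tau)$ vary in a ball in $\mathbb C\times\mathbb R$. As $z$ varies, the bundles on a given line yield a solution of Nahm's equations on $(0,\infty)$, see [Hit].

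The squared norm $g$ of the Nahm triple is convex, with $g''$ proportional to the squared norm of the commutators. The spectral curve is fixed, so $g''\ge cg^2$ when $g$ is large. Hence $g$ is bounded at infinity, and the triple tends to a commuting one along a sequence.

For an eigenvector of $\mu$, the function $\log\|\cdot\|_z$ is convex in $z$. When $\epsilon\ne0$, its limiting slope is that of the rank one solution with the same eigenvalue. So its norm, divided by the norm for that rank one solution, decreases with $z$.

Normalize by the eigenvalue of $D$. By §3.2(a), $\phi=\lim_z\log\|s\|_z$ is a decreasing limit of subharmonic functions. On one of the half-balls, say $\tau>0$, sections of $K$ have norm tending to $0$ and sections of $V$ have bounded norm. This is first seen for $\epsilon\ne0$, by decomposing into eigenvectors, with an error $O(\log|\epsilon|^{-1})$ in the logarithm. The submean inequality makes it locally uniform across $\epsilon=0$.

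Thus $\phi\le j\log|\epsilon|+O(1)$ near the positive $\tau$-axis. The Riesz measure of $\phi$ therefore dominates that of $\frac j2\log(|\vec\epsilon|-\tau)$. The difference of the two functions is subharmonic, hence bounded above near $0$. Now set $\tau=0$. ∎

## 5. Tilting bundles from characteristic $p$

**5.1. Weights.** From now on objects are $\mathsf T$-equivariant, and morphisms are $\mathsf T$-invariant of arbitrary conical degree. A *label* is a pair $x=(F,w)$ with $w\in\mathbb Z$. Put
$$\theta_x=\theta_F,\qquad w_x=w,\qquad w'_x=w+n_F,\qquad h_\gamma(x)=w+n_F/2-\gamma\theta_F.$$
We call $h_\gamma(x)$ the height of $x$. A slope $\gamma$ is *generic* if labels of equal height have equal $\theta$. An *alcove* is a connected component of the set of generic slopes.

For a complex $\mathcal F$, let $\mathcal F_x$ and $\mathcal F^x$ be the parts of its derived fiber at $F$ of weights $w_x$ and $w'_x$. Set
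$$\operatorname{lo}\mathcal F=\min\{h_\gamma(x):\mathcal F_x\ne0\},\qquad\operatorname{hi}\mathcal F=\max\{h_\gamma(x):\mathcal F^x\ne0\}.$$

**Lemma 5.1.1.** *The complex $R\Gamma_{X_+}R\mathcal Hom(\mathcal F,\mathcal G)^{\mathsf T}$ vanishes if $\operatorname{lo}\mathcal F>\operatorname{hi}\mathcal G$. In case of equality it is filtered by the complexes $\mathcal F_x^*\otimes\mathcal G^x[-n]$, for $x$ of that height. For generic $\gamma$ this filtration splits.*

*Proof.* Filter by cells. The largest weight of $H^n_{C_F}(\mathcal O)$ is $-n_F$, with multiplicity one. Cells with equal $\theta$ do not meet each other's closures. ∎

Let $\gamma$ be generic. The window theorem [HL, Theorem 2.10] says that a complex extends uniquely across a closed union of cells if its weights at each added point $E$ are required to lie in a given half-open interval of length $n_E$. So $\mathcal O_{C_F}\otimes t^w$ has a canonical extension $\mathrm{St}^\gamma_x$, whose class is $t^w\mathrm{St}^\gamma_F$.

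Both $\operatorname{lo}$ and $\operatorname{hi}$ of this object equal $h_\gamma(x)$, and both are attained only at $x$. It is exceptional, so it deforms uniquely over $\mathcal B$. The operator $\mu$ acts on it by $\hbar\,h_{\zeta/\hbar}(x)$. Repelling cells give objects $\mathrm{St}^{\gamma,\rm op}_x$ with the same windows.

By Lemma 5.1.1, a complex $\mathcal G$ supported on $X_+$ can be *peeled*. Namely, the cone of $\bigoplus\mathrm{St}_x\otimes\operatorname{RHom}(\mathrm{St}_x,\mathcal G)\to\mathcal G$, summed over $x$ of height $\operatorname{hi}\mathcal G$, has smaller $\operatorname{hi}$.

**5.2. Existence.** Call a tilting generator $\mathcal E$ *adapted* to $\gamma$ if two conditions hold. First, its indecomposable summands and their $\mathsf T$-twists, taken up to grading, can be labeled bijectively as $\mathcal P_x$, with
$$(\mathcal P_x)_x\ne0,\qquad\operatorname{lo}\mathcal P_x=h_\gamma(x).$$
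Second, the same holds for $\mathcal E^\vee$ and $-\gamma$. Adaptedness depends only on the alcove.

**Proposition 5.2.1.** *Every alcove has an adapted tilting bundle. Its deformation to $\mathcal X$ agrees over $\mathcal U$ with a tilting generator on $\mathcal X'$.*

*Proof.* Reduce modulo a large prime $p$.

*Quantization.* The obstructions to an even Frobenius-constant quantization of an exact symplectic variety lie in $H^2(\mathcal O/\mathcal O^p)$, see [BK2], [BV, §1.4]. For a torus-equivariant quantization only the invariant part matters. By Mayer–Vietoris, $H^i(Z,\mathcal O)^S=0$ for $i=1,2$. Moreover $Z$ is Frobenius split, because $\widetilde Y$ is rational Gorenstein [Ha]. So $Z$ has such a quantization, equivariant for $S\times\mathsf T\times\mathbb G_m$.

The even lift of $\zeta$ is a quantum moment map, since there are no symplectic vector fields of degree at most $-2$. By degree and parity, the central lift of $\zeta^p$ is $\zeta^p-\hbar^{p-1}\zeta$.

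Hamiltonian reduction as in [BFG, §4] and [BK3], at $\hbar=1$ and $\zeta$ near $a\in\mathbb F_p$, gives Azumaya algebras on the formal twistor deformations of $X^{(1)}$ and $X'^{(1)}$. They agree over $\mathcal U$. For different $a$ they are Morita equivalent, by bimodules deforming the Frobenius direct images of powers of $\mathcal L$.

*Splitting.* We use three known results.

- The Brauer class for $a=0$ is that of the Liouville $1$-form [BV, §1.7].
- The class of a $1$-form descends étale locally along a resolution with $R^1\pi_*\mathcal O=R^2\pi_*\mathcal O=0$ [KT]. Hence the algebras split near the central fiber.
- Derived global sections give an equivalence for all $a$ outside a set whose size is bounded independently of $p$ [Ka, §§3–4].

So we obtain splitting bundles $\mathcal V_a$, which are tilting generators for all but boundedly many $a$. After a twist by a line bundle, those on the two sides agree over $\mathcal U$. Evenness shows that $2c_1(\mathcal V_0)/p^n$ is integral, hence so is $c_1(\mathcal V_0)/p^n$. We may therefore take $a\in\mathbb Z$ and arrange that $c_1(\mathcal V_a)/p^n=(a/p)c_1(\mathcal L)$. Choose $\gamma=a/p$ in a fixed compact subinterval of the alcove.

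*Weights.* The fiber of $\mathcal V_a$ at $F$ is the simple module of a restricted Weyl algebra. Up to a shift independent of $F$, its lowest $\mathsf T$-weight is $a\theta_F-\frac{p-1}2n_F$, with multiplicity one.

Twist $\mathcal V_a$ by $t^{-k}$ and take invariants of the Frobenius kernel of $\mathsf T$. This gives a $\mathsf T^{(1)}$-equivariant bundle $\mathcal V(k)$. Put $k(x)=-p\,h_\gamma(x)+n_F/2$. Then $\mathcal V(k)_x$ is zero for $k(x)>k$ and is a line for $k(x)=k$.

For fixed $k$ these lines lie in different summands. To see this, choose a homogeneous invariant function separating the fixed points of a general fiber of $\mathcal X$, and quantize it. Its eigenvalues on the lines are polynomials in $a$, of bounded degree, with distinct leading terms. They are distinct for all but boundedly many $a$.

*Lifting.* By rigidity, all summands acquire a grading, extend over $\mathcal X$ and $\mathcal X'$, and lift to characteristic zero, as in [BK3], [Ka]. The two lifts still agree over $\mathcal U$. Indeed, their endomorphism algebra is Cohen–Macaulay over $\mathcal Y$, so $H^1(\mathcal U,\mathcal End)=0$.

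Let $\mathcal P_x$ be the indecomposable summand of the lifted $\mathcal V(k(x))$ which contains the line at $x$. If $(\mathcal P_x)_z\ne0$, then $k(z)\le k(x)$. For large $p$ this gives $h_\gamma(z)\ge h_\gamma(x)$. It also shows that the $\mathcal P_x$ are pairwise non-isomorphic. They exhaust the summands, since $K_0(X)$ has rank $|X^{\mathsf T}|$. Highest weights give the assertion for the dual. ∎

**5.3. Standard modules.** Identify complexes on $X$ with complexes of modules over $\operatorname{End}\mathcal E$.

**Lemma 5.3.1.** *Each $\mathrm{St}^\gamma_x$ is a module. The bundles $\mathcal P_x$ depend only on the alcove.*

*Proof.* Let $S_y$ be the simple module attached to $\mathcal P_y$. If $\operatorname{hi}S_y$ is attained at $z$, Lemma 5.1.1 gives $\operatorname{RHom}(\mathcal P_z,S_y)\ne0$, so $z=y$. It follows that $(\mathcal P_x)_y$ has dimension $\delta_{xy}$ when the heights of $x$ and $y$ agree.

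The cohomology modules of $\mathrm{St}_x$ involve only those $S_y$ with $h_\gamma(y)\le h_\gamma(x)$. For these, $\operatorname{RHom}(\mathrm{St}_x,S_y)=\delta_{xy}\mathbb C$. Hence $\mathrm{St}_x$ lies in degrees $\le0$.

Its Grothendieck dual, shifted by $n$, is a stable envelope of slope $-\gamma$. So it lies in degrees $\le0$ for $\mathcal E^\vee$. Since $\dim Y_+\le n$, duality on $Y$ shows that $\mathrm{St}_x$ lies in degrees $\ge0$.

Let $\mathcal E'$ be another adapted bundle. Peeling $S_y$ uses only the objects $\mathrm{St}_x[i]$ with $i\ge0$. So $\operatorname{Ext}^{>0}(\mathcal E',S_y)=0$, and hence $\operatorname{Ext}^{>0}(\mathcal E',\mathcal E)=0$. By symmetry, the two bundles have the same summands. ∎

Quantize $\mathcal E$, and let $A$ be the resulting algebra. Apply $*$ to the dual of the bundle on $\mathcal X'$. The result is a tilting bundle on $\mathcal X$ with the same $\mathsf T$-weights. By the lemma, each $\mathcal P_x$ is isomorphic to its conjugate dual up to a grading shift.

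The shift is even. Indeed, take a section which is nonzero on the line $(\mathcal P_x)_x$ for $\zeta\ne0$. Its norm at $F$ is a nonzero polynomial in $\zeta$.

Regrade to make the shift zero. Since the degree zero endomorphism ring is local, the isomorphism can be chosen Hermitian. Thus $*$ extends to all morphisms between the $\mathcal P_x$ and the twists of $\mathcal O_\hbar$. We may still change the sign of the Hermitian structure on each $\mathcal P_x$.

## 6. The algebra of a wall

**6.1. The block.** Fix $h_0$ and let $\Lambda=\{x:h_\ell(x)=h_0\}$, ordered by $\theta_x$. Take $\mathcal E$ adapted to $\ell-$. Put $\Delta_x=\mathrm{St}^{\ell-}_x$ and $\nabla_x=\mathrm{St}^{\ell+}_x$.

Let $\mathcal D$ be the category generated by the $\Delta_x$, $x\in\Lambda$. Peeling shows that it consists of the complexes supported on $X_+$ with $\operatorname{lo}\ge h_0\ge\operatorname{hi}$ at slope $\ell$. In particular it contains the $\nabla_x$.

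Lemma 5.1.1 gives $\operatorname{RHom}(\Delta_x,\nabla_y)=\delta_{xy}\mathcal B$. It also shows that $\operatorname{RHom}(\mathcal P_x,\nabla_y)$ is free and lies in degree $0$. The same holds for $\Delta_y$, by Lemma 5.3.1.

So the objects $P_x\in\mathcal D$ representing $\operatorname{RHom}(\mathcal P_x,-)$ have $\Delta$-filtrations and no higher extensions between them. Hence $\mathcal D\simeq D^b(R)$ for a graded quasi-hereditary $\mathcal B$-algebra $R$, with idempotents $e_x$, standard modules $\Delta_x$ and costandard modules $\nabla_x$.

The module $P_x$ is the largest quotient of $\mathcal P_x$ without labels of height above $h_0$. Therefore $*$ descends to $R$, and $R/\mathfrak mR$ is basic. The central element $N=\mu-h_0\hbar$ satisfies $N^*=-N$ and acts on $\Delta_x$ by $\theta_x\epsilon$.

**Lemma 6.1.1.** *All stable envelopes are sheaves.*

*Proof.* Being an $R$-module, $\nabla_y$ is an iterated extension of objects $\Delta_x[i]$ with $i\ge0$. Cross successive walls and use that tensoring by $\mathcal L$ raises the slope by one. We find that $\operatorname{RHom}(\mathcal E,\mathrm{St}\otimes\mathcal L^k)$ lies in degrees $\le0$ for all $k\ge0$. So $\mathrm{St}$ has no cohomology sheaves in positive degrees. The same holds for its shifted dual, and its support has dimension $n$. ∎

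From now on $\ell$ is large in its class. Then $\mathcal E$ and all envelopes of slopes $\ell\pm$, including the opposite ones, have no higher cohomology. Moreover, $\theta_x<\theta_y$ implies $w_x<w_y$ and $w'_x<w'_y$ in $\Lambda$. Finally, $R\Gamma$ is a derived equivalence at $(1,\ell)$ [BPW, Theorem A].

**6.2. Global sections.** The functor $\Gamma$ has no higher cohomology on standard or costandard modules. So it is exact on $R$-modules, and its weight $w$ part is represented by a projective module:
$$\Gamma(M)_w=\bigoplus\nolimits_xV_x\otimes e_xM .$$
By the cell filtration, $V_x=0$ if $w_x<w$, and $V_x$ has rank one if $w_x=w$.

At $(1,\ell)$, peeling identifies $\mathcal D$ with the equivariant complexes supported on $X_+$ on which $\mu-h_0$ is nilpotent. Thus $\Gamma$ identifies modules over the specialization of $R$ with the corresponding summand of $\mathcal O_\ell$. Flatness over $\mathcal B$ gives $\operatorname{ch}\Gamma(\Delta_x)=\chi_F$ with respect to $\hat\mu$.

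**Lemma 6.2.1.** *In a formal neighborhood of $(1,\ell)$, the functor $\Gamma$ commutes with Hermitian duality.*

*Proof.* We have $\Gamma(M)=\operatorname{Hom}(\mathcal O_\hbar,\mathcal E)\otimes_AM$. The operation $*$ gives a natural map $b_M:\Gamma(M^\vee)\to\Gamma(M)^\vee$. It suffices to show that $b_M\ne0$ for simple $M$ at $(1,\ell)$.

If $b_M=0$, then $M$ is killed by all morphisms factoring through twists of $\mathcal O_\hbar$. Hence it is supported on $Y^{\rm sing}$. Now $\dim(Y_+\cap Y^{\rm sing})<n$, while the support of $\Delta_x$ has dimension $n$. So $b$ is nonzero on some constituent of each $\Delta_x$.

Let $M$ be a nonsplit extension of two distinct simple modules. Then $b_M$ is a map between nonsplit extensions with the same head and the same socle. It cannot vanish on exactly one of them. Since $\Delta_x$ is indecomposable, $b$ is nonzero on all its constituents. ∎

**6.3. The semiregular bimodule on the wall.** Peel $R\Gamma_{X_+}(\mathcal O_\hbar\otimes t^{w'})[n]$. Lemma 5.1.1, applied to both $X_+$ and $X_-$, gives
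$$\operatorname{RHom}(\mathrm{St}^{\rm op}_x,\mathrm{St}_y)=\delta_{xy}\mathcal B[-n].$$
By Serre duality, the multiplicity complex of $\mathrm{St}_y$ is dual, modulo $\mathfrak m$, to $R\Gamma(\mathrm{St}^{\rm op}_y)_{w'}$. It is therefore free and lies in degree $0$, for both slopes $\ell\pm$.

So the subquotient of height $h_0$ is a tilting $R$-module $\bigoplus_yT_y\otimes V'_y$. Here $T_y$ is indecomposable, $V'_y=0$ if $w'_y>w'$, and $V'_y$ has rank one if $w'_y=w'$.

Give $T_y$ a perfect Hermitian form extending the form on $\Delta_y$ for which $\langle e_y,e_y\rangle=1$. Put $H_{xy}=e_xT_y$, and let $R'=\operatorname{End}(\bigoplus T_y)$ be the Ringel dual algebra.

All the pieces obtained by peeling have free global sections and no higher cohomology. Hence the filtered space $H^{h_0}$ of §4.1 is the specialization of
$$\mathbf V=\bigoplus\nolimits_{x,y}V_x\otimes H_{xy}\otimes V'_y.\tag{6.3.1}$$
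By Lemma 6.2.1 and full faithfulness, its form near $(1,\ell)$ is obtained from the forms on the $H_{xy}$ by applying invertible matrices $\beta$ over $R$ and $\beta'$ over $R'$.

If $w=w_x$ and $w'=w'_y$, the corresponding diagonal entries have nonzero real scalar parts $\beta_x$ and $\beta'_y$. Choose the sign of the Hermitian structure on $\mathcal P_x$ so that $\beta_x>0$.

Put $\bar H_{xy}=H_{xy}/\epsilon H_{xy}$. This is a free $\mathbb C[\hbar]$-module, with the saturated monodromy filtration $W$ of $N$. Call a class in $\operatorname{gr}^W\bar H_{xy}$ *singular* if it is killed by all $e_zRe_x$ with $\theta_z>\theta_x$, and by all maps $T_y\to T_z$ with $\theta_z<\theta_y$.

**Lemma 6.3.2.** *A nonzero singular class $u\in\operatorname{gr}^W_j\bar H_{xy}$ has degree at least $-j$. If $u$ is primitive of degree $-j$, then $\langle u,(\varsigma N)^ju\rangle>0$.*

*Proof.* Take $w=w_x$ and $w'=w'_y$, and regard $u$ as an element $s$ of $\operatorname{gr}^W\mathbf V$. Singularity gives $\langle s,s'\rangle=\beta_x\beta'_y\langle u,s'_{xy}\rangle$. The right side vanishes when $\deg u+\deg s'_{xy}<0$, because the form on $H_{xy}$ is polynomial.

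By (4.1.2) we get $2\deg u+2j\ge0$. In case of equality, $s$ is orthogonal to the preceding step of $F$ for the form $\langle\,\cdot\,,N^j\cdot\,\rangle$. So Proposition 4.1.1 determines the sign. The case $x=y$ shows that $\beta'_y>0$, and the assertion follows. ∎

## 7. Proof of the main theorem

**7.1. The inductive statement.** Put $M_{xy}=e_x\Delta_y\subset H_{xy}$. Its dual lattice is $M_{xy}^\vee=e_x\nabla_y$. Since $R/\mathfrak mR$ is basic,
$$M_{xy}\subset\mathfrak mM^\vee_{xy}\qquad(x\ne y).\tag{7.1.1}$$
Lifts of bases of these modules give the usual cellular basis $\{uu'^*\}$ of $R$. An *arrow* is a lift to $e_xRe_z$ of a degree one element of $M_{xz}$. A *path* is a product of arrows.

**Proposition 7.1.2.** *Let $\theta_x<\theta_y$.*

(A) *The module $M_{xy}$ has an orthogonal homogeneous basis, in positive degrees, with $\langle u,u\rangle=\epsilon^{\deg u}$. The $\mathbb C[\epsilon]$-span of this basis is spanned by paths. The same holds for $R'$, with $-\epsilon$ in place of $\epsilon$.*

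(B) *The module $\operatorname{gr}^W_j\bar H_{xy}$ is generated in degree $-j$ and consists of singular classes.*

We use induction on $w'_y-w_x$. Each step below is carried out for all pairs with the given value before we proceed to the next. It is also carried out for $R'$, with $\theta$ and $\epsilon$ replaced by their negatives. Call $z$ *intermediate* if $\theta_x<\theta_z<\theta_y$.

**7.2. A factorization of $N$.** Expand $Ne_x$ in the cellular basis. As an operator on $T_y$ it has the form
$$Ne_x=\theta_x\epsilon\, e_x+\sum\nolimits_ac_a\,aa^*+\Xi,\qquad\Xi\in e_xRe_yRe_x .$$
Here $a$ runs over orthonormal bases of arrows in $e_xRe_z$, for intermediate $z$, and the $c_a$ are real.

We claim that $c_a<0$. For $u\in M_{xz}$ of degree one,
$$(\theta_z-\theta_x)\epsilon\langle u,u\rangle=\sum c_a\langle a^*u,a^*u\rangle.$$
The norms on the right lie in $\mathbb R_{\le0}\epsilon^2$ for arrows attached to $z$. They lie in $\mathbb R_{\ge0}\epsilon^2$ for arrows attached to smaller labels. The claim follows by induction on $\theta_z$. Rescale the arrows so that $c_a=-1$.

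Put $M=M_{xy}$ and $m=\theta_y-\theta_x$. Let $Q$ be the sum of one copy of $M_{zy}$ for each arrow $a\in e_xRe_z$. Put $d=(a^*):M\to Q$ and $d^\dagger=(a):Q\to M$. Both maps extend to the dual lattices, and
$$d^\dagger d=\Xi-m\epsilon,\qquad \Xi M^\vee\subset M.\tag{7.2.1}$$

Let $Q^0$ be the $\mathbb C[\epsilon]$-span of the basis of $Q$ given by (A). A degree one operator between lattices as in (A), which also preserves their duals, has a matrix independent of $\hbar$. Indeed, its entry from degree $i$ to degree $i'$ has degree $i+1-i'$ and is divisible by $\epsilon^{i-i'}$.

In the cellular basis, each entry $a^*a'$ of $dd^\dagger$ is a combination of $\epsilon$ and of products of two such operators. So $dd^\dagger$ is independent of $\hbar$.

**7.3. Statement (B) for $j\ne0$.** Let $u$ be primitive in $\operatorname{gr}^W_j\bar H_{xy}$, with $j>0$. Since $N$ kills $\bar H_{yy}$, we have $N^j\Xi=0$. Thus
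$$\sum\nolimits_a\langle a^*u,N^ja^*u\rangle=-\langle u,N^{j+1}u\rangle=0 .$$
The classes $a^*u$ are primitive. By induction and Lemma 6.3.2, all the terms have the same sign. So each $a^*u$ vanishes in $\operatorname{gr}^W$.

By (A) for smaller pairs, and by the same argument for $R'$, every class in $\operatorname{gr}^W_j$ with $j\ne0$ is singular. So its degree is at least $-j$. The perfect pairing between $\operatorname{gr}^W_j$ and $\operatorname{gr}^W_{-j}$ forces all generators to have degree $-j$.

Consequently $W_{-1}\bar H_{xy}=\bigoplus_{j\ge1}I^j[\hbar]$, where $I^j$ is the degree $j$ part of $W_{-j}$. For parity reasons, arrows lower $W$ in all the spaces just considered. So $d^\dagger$ sends the paths spanning $Q^0$, modulo $\epsilon$, into $\bigoplus I^j$. We conclude that
$$d^\dagger\text{ and }d\text{ have constant matrices modulo }\epsilon\text{ in suitable dual bases of }M,\ M^\vee.\tag{7.3.1}$$
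Here $d$ is viewed as a map $M^\vee\to Q^\vee$.

**7.4. The degrees of $M$ are positive.** First, $d$ kills $M_{\le0}$. Indeed, for such $u$ the element $du$ has degree at most $1$, while $\langle du,du\rangle\in\mathfrak m^2$ by (7.1.1) and (7.2.1).

Next, suppose that $d\xi=\hbar q$, with $\xi\in M^\vee$ of degree at most $-2$ and $q\in Q^\vee$. We claim that $q\in dM^\vee$. By (7.3.1) we may assume $q=\epsilon q'$. Since $\Xi\xi\in M_{\le0}$, applying $dd^\dagger$ gives $dd^\dagger q'=-mq$. This proves the claim.

Now let $u\ne0$ be an element of $M$ of minimal degree, and suppose $\deg u\le0$. By (7.1.1), $u=\epsilon\xi_1+\hbar\xi_2$. Since $du=0$, we have $d\xi_1=\hbar q$ and $d\xi_2=-\epsilon q$ for some $q$. By the claim we may arrange that $d\xi_1=d\xi_2=0$.

Then $\epsilon\xi_i\in M$, by (7.2.1). Modulo $\epsilon$, this element is orthogonal to $M$ and is killed by $d$ and $N$. It lies in $\Delta_y$, so it is also killed by the maps to smaller tilting modules. Its class in $\operatorname{gr}^W_0$ is therefore singular, primitive and isotropic, of degree at most $0$. By Lemma 6.3.2 this class vanishes.

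Since $W_{-1}$ lies in positive degrees, $\epsilon\xi_i$ vanishes modulo $\epsilon$. Hence $\xi_i\in M$, contrary to minimality. Thus $M_{\le0}=0$.

**7.5. An orthogonal basis.** Let $\xi$ be a vector of the basis (7.3.1) of $M^\vee$. Then $\deg\xi\le-1$, and $d\xi=q_0+\hbar\epsilon q'$ with $q_0\in(Q^0)^\vee$.

The element $(dd^\dagger+m\epsilon)d\xi=d\Xi\xi$ of $Q$ has degree at most $2$, so it lies in $Q^0$. Hence $(dd^\dagger+m\epsilon)q'=0$. Replacing $\xi$ by $\xi+\hbar d^\dagger q'/m$, we achieve $d\xi=q_0$. Now
$$m\epsilon\langle\xi,\xi'\rangle=\langle\xi,\Xi\xi'\rangle-\langle d\xi,d\xi'\rangle,\tag{7.5.1}$$
and the first term on the right is a polynomial of degree at most $0$. So the Gram matrix and $d$ are independent of $\hbar$, and we may work over $\mathbb C[\epsilon]$.

Let $k\ge2$, and let $\xi$ lie in the radical of the form on $M^\vee_{-k}$. Then $d\xi$ is orthogonal to $Q^\vee_{-k-1}$. So it is a combination of dual basis vectors of degree $1-k$, and the form is definite on their span. By (7.5.1) it is isotropic, so $d\xi=0$. Hence $\epsilon\xi\in M_{\le0}=0$.

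The form is also nondegenerate on $M^\vee_{-1}$, because $M^\vee$ is generated in negative degrees. The Gram–Schmidt process now gives an orthogonal homogeneous basis of $M$ with $\langle u,u\rangle=\pm\epsilon^{\deg u}$.

**7.6. The signs.** Take $w=w_x$ and $w'=w'_y$ in (6.3.1). The eigenbundle for the largest $\theta$ is
$$D=\bigoplus\nolimits_{z,\ \theta_{y'}=\theta_y}V_z\otimes M_{zy'}\otimes V'_{y'} .$$
For small rational $\epsilon>0$ it is polarized, by Proposition 4.1.1.

A basis vector of $M_{zy'}$ of degree $j$ lies in $\epsilon^jM^\vee_{zy'}$. Divide the corresponding vectors of $D$ by $\epsilon^{j/2}$. This does not change the filtration $F$. By Lemma 4.2.1, the rescaled vectors have bounded Hodge norms.

In the rescaled basis, arrows and their adjoints tend to $0$ with $\epsilon$. So do the cellular generators belonging to the pairs under consideration, since they join degree $0$ to a positive degree. Hence the form on $D$ converges to a nondegenerate form for which the summands with different $z$, $y'$ or $j$ are orthogonal.

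Since the Hodge norms are bounded, this limit is polarized. So is each of its orthogonal filtered summands. As $\beta_x\beta'_y>0$, all the signs in §7.5 are positive.

**7.7. End of the induction.** Let $\xi$ be a combination of dual basis vectors of degree $-k\le-2$, and suppose that $d\xi=\epsilon q$. By the computation of matrix entries in §7.2, $q$ is a combination of dual basis vectors of degree $-k-1$. Then (7.5.1) reads $m|\xi|^2=-|q|^2$, so $\xi=0$.

Dually, $d^\dagger$ is surjective modulo $\mathfrak m$ in degrees at least $2$. This completes (A).

The factorization of §7.2 now includes the arrows attached to $y$, and has no remainder $\Xi$. The argument of §7.3 then applies also to $j=0$. This proves (B), and Proposition 7.1.2. ∎

**7.8. Proof of Theorem 1.2.1.** Let $G_{xy}$ be the graded rank of $M_{xy}$. By (A), the matrix $G$ is unitriangular with off-diagonal entries in $v\mathbb N[v]$. The graded rank of $e_x\nabla_y$ is $\bar G_{xy}$. Since $\Delta_x$ and $\nabla_x$ are the stable envelopes of slopes $\ell-$ and $\ell+$, we obtain $\bar G=G\mathsf R$. Hence $\mathsf R\bar{\mathsf R}=1$.

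If conjugation by a diagonal matrix $\mathsf D$ of powers of $v$ preserves this relation, then $\mathsf D^2$ commutes with $\mathsf R$. So $\mathsf D$ commutes with $\mathsf R$ too. Uniqueness of $G$ is the usual Kazhdan–Lusztig recursion. This proves (i).

By (A), the form on $M_{xy}$ vanishes at $\epsilon=0$ for $x\ne y$. So the simple $R$-module $L_y$ at $(1,\ell)$ has $e_xL_y=0$, and $[\Delta_y:L_x]=G_{xy}(1)$. Together with §6.2 this proves (ii).

Finally, Lemma 6.2.1 shows that $\Gamma$ preserves Jantzen filtrations. By (A), the $j$-th layer of $\Delta_y$ is spanned by the basis vectors of degree $j$. The radical of the specialized algebra is generated by arrows and their adjoints. Modulo $\epsilon$ these raise the Jantzen filtration, so the layers are semisimple. This proves (iii). ∎
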